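\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ch}{\mathfrak C}

\begin{document}

\title[A local $Tb$ theorem without energy]{A two weight local $Tb$ theorem with $L^2$ testing functions and no energy condition for smooth fractional singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a two weight local $Tb$ theorem for $\alpha$-fractional singular integrals on $\R^n$ in which the accretive testing functions need only lie in $L^2$. For every kernel with smoothness of order $s>n-\alpha$, the only side condition is a Muckenhoupt condition without tails. For kernels of order $s>1$ the theorem holds under the energy conditions. This answers the question about $p=2$ raised by Grigoriadis, Paparizos, Sawyer, Shen and Uriarte-Tuero. The measures need not be doubling and may have common point masses.
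\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two lines of research grew out of the $T1$ theorem of David and Journ\'e \cite{DaJo}. One varies the underlying measures, and the other varies the testing functions. They meet in the two weight local $Tb$ theorem of Grigoriadis, Paparizos, Sawyer, Shen and Uriarte-Tuero \cite{GPSSU}. That theorem has two hypotheses one would like to remove. The testing functions must be controlled in $L^p$ for some $p>2$, and the measures must satisfy energy conditions, which are not necessary in general \cite{SSU3}. We remove the first hypothesis for all kernels considered there, and both hypotheses for all sufficiently smooth kernels.

\subsection{Weighted spaces}
Following Nazarov, Treil and Volberg \cite{NTV3}, the two weight $T1$ theorem for the Hilbert transform was proved in \cite{LSSU,Lac,Hyt}. In higher dimensions it was obtained under energy conditions in \cite{SSU1,LaWi,SSU2}. Very recently Li, Shen, Volberg and Wick \cite{LSVW} proved it for the Riesz transforms with no side condition. They reduce the norm inequality to testing on polynomials. They then verify these tests by induction on the dimension of semialgebraic sets, using the normal component of the Riesz kernel.

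\subsection{$Tb$ theorems}
The global and local $Tb$ theorems are due to David, Journ\'e and Semmes \cite{DaJoSe} and to Christ \cite{Chr}. For one nondoubling measure see \cite{NTV1,NTV2,HyMa}; in that setting Lacey and Martikainen \cite{LaMa} reached $L^2$ testing functions. For two weights, the case $p>2$ is treated under energy conditions in \cite{SSU4} for $n=1$ and in \cite{GPSSU} for all $n$. Well localized operators are treated in \cite{BKW}. The closest result without energy is due to Li, Sawyer, Shen and Wick \cite[Theorem 2.1]{LSSW}. It concerns the Riesz transform, with a single positive testing function for each measure, subject to a reverse H\"older inequality of exponent greater than $2$.

\subsection{Challenges in the $L^2$ theory without energy}
\begin{enumerate}
\item \textbf{Boundaries of cubes.} We select a random tree of doubling cubes with small boundaries, in the spirit of \cite{DaMa,NTV1}. We then replace $T$ by a model operator whose interactions across each cube have bounded rank. Related reductions to perfect dyadic operators \cite{AHMTT} appear in \cite{AuYa}.
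\item \textbf{Rough testing functions.} Martingale differences adapted to $L^2$ testing functions behave badly. We use the given functions only once, and afterwards work with testing functions produced by a resolvent, a device familiar from the Kato problem \cite{AHLMT}. Their square function is controlled by iterating the matrix Carleson embedding theorem of Culiuc and Treil \cite{CuTr}.
\item \textbf{Degenerate polynomials.} As in \cite{LSVW}, high order Taylor expansion takes the place of energy, and the difficulty is that a polynomial may nearly vanish on the support of a measure. We handle this by induction on the dimension of a \emph{linear space} of polynomials, which uses no special property of the kernel.
\item \textbf{Truncation.} The $Tb$ hypothesis is not inherited when the small cubes of the tree are discarded. We keep them, and renorm the domain of the operator on them.
\end{enumerate}

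\subsection{A two weight local $Tb$ theorem}
The precise form of the following statement is Theorem \ref{main}.

\begin{thm}\label{brief}
Let $T$ be an $\alpha$-fractional singular integral on $\R^n$ with kernel of order $s$, and let $\sigma,\omega$ satisfy the Muckenhoupt condition. Suppose either that $s>n-\alpha$, or that $s>1$ and the energy conditions hold. Let $\mathbf b,\mathbf b^*$ be $2$-weakly accretive families. Then $T_\sigma$ is bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if the $\mathbf b$-testing and $\mathbf b^*$-testing conditions hold.
\end{thm}

The second alternative contains the main theorem of \cite{GPSSU} and answers the second open question listed there.

\subsection{Application: smooth kernels}
The first alternative covers every standard $C^\infty$ kernel, and applies to vector kernels componentwise. No ellipticity or antisymmetry is assumed. The Muckenhoupt conditions are necessary for the vector of fractional Riesz transforms \cite{SSU1,SSU2}. Hence its boundedness is characterized by the Muckenhoupt and $Tb$ conditions, without the geometric constraints of \cite[Theorem 1.2]{GPSSU}. The choice $b_Q=b_Q^*=\one_Q$ gives a $T1$ theorem without energy for all kernels of order $s>n-\alpha$.

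\subsection{Limits of the method}
Our energy-free argument needs the strict inequality $s>n-\alpha$, which enters in \eqref{tail}. We make no claim without energy conditions when $s\le n-\alpha$.

\section{The local $Tb$ theorem and proof preliminaries}

We put $d=n-\alpha\in(0,n]$. Distances are taken in the maximum norm, and $B(x,t)$ is the open ball. Cubes are half-open with sides parallel to the axes, and $Q$ has side $\ell_Q$ and center $c_Q$. A \emph{scale} is an integer power of $2$. The measures $\sigma,\omega$ are locally finite positive Borel measures on $\R^n$.

\subsection{Standard fractional singular integrals}
Let $s>0$ and let $k$ be the largest integer less than $s$. A kernel $K$ has \emph{order $s$} if both $K(x,y)$ and $\overline{K(y,x)}$ satisfy
\begin{align*}
|\nabla_x^jK(x,y)|&\le C_{CZ}|x-y|^{-d-j},&&0\le j\le k,\\
|\nabla_x^kK(x,y)-\nabla_x^kK(x',y)|&\le C_{CZ}|x-x'|^{s-k}|x-y|^{-d-s},&&|x-x'|\le\tfrac12|x-y|.
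\end{align*}
The kernels of \cite{GPSSU} have order $1+\delta$. Smooth truncation preserves these bounds uniformly. We therefore fix a \emph{truncated} kernel, one that vanishes unless $t_0\le|x-y|\le R_0$ for some scale $t_0$ and some $R_0<\infty$. No constant will depend on $t_0$ or $R_0$. We write $Tf(x)=\int K(x,y)f(y)\,d\sigma(y)$, and $\mathfrak N$ for its norm from $L^2(\sigma)$ to $L^2(\omega)$.

\subsection{Weakly accretive functions and $\mathbf b$-testing}
A family $\mathbf b=\{b_Q\}$ indexed by cubes is \emph{$2$-weakly $\sigma$-accretive} if $b_Q$ vanishes off $Q$ and
\[
\Big|\int_Qb_Q\,d\sigma\Big|\ge c_{\mathbf b}\,\sigma(Q),\qquad \int_Q|b_Q|^2d\sigma\le C_{\mathbf b}^2\,\sigma(Q).
\]
Given such a family and a $2$-weakly $\omega$-accretive family $\mathbf b^*$, let $\mathfrak T,\mathfrak T^*$ be the best constants in
\[
\int_Q|Tb_Q|^2d\omega\le\mathfrak T^2\sigma(Q),\qquad \int_Q|T^*b^*_Q|^2d\sigma\le(\mathfrak T^*)^2\omega(Q).
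\]

\subsection{Muckenhoupt and energy conditions}
Our Muckenhoupt constant, a quantity also used in \cite{LSVW}, is
\[
\mathsf A^2=\sup_Q\ \ell_Q^{-2d}\,(\omega\times\sigma)\{(x,y)\in Q\times Q:x\ne y\}.
\]
It satisfies $\mathsf A^2\lesssim\mathfrak A_2^\alpha$, where $\mathfrak A_2^\alpha$ is the sum of the one-tailed and punctured constants of \cite{GPSSU}. To see this, let $z,z'$ be the common atoms in $Q$ of largest $\omega$-mass and largest $\sigma$-mass. The punctured conditions control the pairs with $x\ne z$ or $y\ne z'$, and all pairs if there is no common atom. If $z\neq z'$, the one-tailed condition on the cube with center $z$ and side $|z-z'|$ controls the remaining pair.

Put $\omega^\circ(Q)=\inf_{z\in Q}\omega(Q\setminus\{z\})$. The definition of $\mathsf A$ gives
\begin{equation}\label{A2}
\omega^\circ(Q)\sigma(Q)\le\mathsf A^2\ell_Q^{2d},\qquad \omega(Q)\sigma(2^jQ\setminus Q)\le\mathsf A^2(2^j\ell_Q)^{2d}.
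\end{equation}
Tiling by cubes of side $t$ and taking Hilbert--Schmidt norms shows that
\begin{equation}\label{scale}
\text{the kernel }t^{-d}\one_{\{0<|x-y|\le t\}}\text{ has norm }\lesssim\mathsf A\text{ from }L^2(\sigma)\text{ to }L^2(\omega).
\end{equation}
In particular, passing between the usual kinds of truncation changes $\mathfrak N,\mathfrak T,\mathfrak T^*$ by $O(\mathsf A)$.

The energy constant $\mathfrak E$ is the least number such that, whenever $I_r$ are disjoint subcubes of a cube $I$,
\[
\sum_r\Big(\int_I\frac{d\sigma(y)}{(\ell_{I_r}+|y-c_{I_r}|)^{d+1}}\Big)^2\inf_z\int_{I_r}|x-z|^2d\omega(x)\le\mathfrak E^2\sigma(I),
\]
and the same holds with $\sigma$ and $\omega$ interchanged.

\subsection{The two weight local $Tb$ theorem}

\begin{thm}\label{main}
Let $0\le\alpha<n$, let $K$ be a truncated kernel of order $s$, and let $\mathbf b,\mathbf b^*$ be $2$-weakly accretive for $\sigma,\omega$ respectively.
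\begin{enumerate}
\item If $s>n-\alpha$, then $\mathfrak N\lesssim\mathfrak T+\mathfrak T^*+\mathsf A$.
\item If $s>1$, then $\mathfrak N\lesssim\mathfrak T+\mathfrak T^*+\mathsf A+\mathfrak E$.
\end{enumerate}
Conversely, $\mathfrak T+\mathfrak T^*\lesssim\mathfrak N$. The constants depend only on $n,\alpha,s,C_{CZ}$ and the accretivity constants.
\end{thm}

The converse is immediate. After multiplying $\sigma$ by a constant, \emph{we assume that the right hand side of the inequality to be proved is at most $1$}. In case (1) put $\epsilon=(s-d)/4$. In case (2) put $\epsilon=1$ and assume, as we may, that $s\le2$. Let $M=2d+2\epsilon$. All hypotheses are symmetric in $\sigma$ and $\omega$, so every estimate below has a dual version.

\subsection{Organization of the proof}
Section \ref{Stree} constructs the tree. Sections \ref{Ssplit} and \ref{Sstop} compare $T$ with a model operator $S$. Sections \ref{Sres} and \ref{Spoly} prove a $Tb$ theorem for such models. The scheme is as follows.
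\[
\begin{array}{ccccc}
T\ =&\text{cancellative form}&+\quad\text{change of symbols}\quad+&\text{model }S\\[2pt]
&\fbox{Proposition \ref{cancel}}&\fbox{Proposition \ref{smoothsym} or \ref{energysym}}&\fbox{Theorem \ref{treeTb}}
\end{array}
\]

\section{Good cubes and the random tree}\label{Stree}

\subsection{Regular scales}
Let $a(x,t)^2=t^{-2d}(\omega\times\sigma)\{(z,y)\in B(x,t)^2:z\ne y\}$, so that $a\lesssim1$. A scale $t$ is \emph{regular at $x$} if $a(x,t)>0$ and $a(x,2^jt)\le2^{\epsilon j}a(x,t)$ for all $j\ge0$.

\begin{lem}\label{regular}
\begin{enumerate}
\item If $t$ is regular at $x$, then $0<\mu(B(x,2^jt))\le2^{Mj+1}\mu(B(x,t))$ for $\mu=\sigma,\omega$ and $j\geq 0$.
\item If exactly $N$ of the scales $t,2t,\dots,2^{i-1}t$ are regular at $x$, then $a(x,t)\lesssim\min(1,2^{(d+\epsilon)N-\epsilon i})$.
\end{enumerate}
\end{lem}

\begin{proof}
With $B=B(x,t)$ we have
\[
\omega(B)\sigma(2^jB\setminus B)\le(2^jt)^{2d}a(x,2^jt)^2\le2^{Mj}t^{2d}a(x,t)^2\le2^{Mj}\omega(B)\sigma(B),
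\]
and (1) follows. For (2), let $\tilde a(t)=\sup_{j\ge0}2^{-\epsilon j}a(x,2^jt)$. We always have $\tilde a(t)\le2^d\tilde a(2t)$, and $\tilde a(t)=2^{-\epsilon}\tilde a(2t)$ if $t$ is not regular. Now iterate.
\end{proof}

\subsection{The tree}
Write $\partial_tQ=\{x:\dist(x,\partial Q)\le t\}$. A cube $Q$ is \emph{good} if its vertices lie in $t_0\mathbb Z^n$, its side is a scale $\ge2t_0$, and for $\mu=\sigma,\omega$,
\begin{equation}\label{good}
0<\mu(2^jQ)\le C_12^{Mj}\mu(Q)\quad(j\ge0),\qquad \mu(\partial_tQ)\le C_1(t/\ell_Q)^{1/2}\mu(Q)\quad(t_0\le t\le4\ell_Q).
\end{equation}
The constant $C_1$ is fixed in Lemma \ref{capture}.

Let $Q_0$ be a good cube, let $\ell_0=\ell_{Q_0}$, and let $\mathcal D$ be the standard dyadic grid. Let $\xi_0,\xi_1,\dots$ be independent and uniformly distributed in $t_0\mathbb Z^n\cap[0,\ell_0)^n$. Generation $0$ consists of $Q_0$. The \emph{children} of a cube $Q$ of generation $i$ are the maximal cubes $L\in\xi_i+\mathcal D$ among those that are good and satisfy $4L\subset Q$. They need not cover $Q$. There are finitely many generations, so the probability space $(\Omega,\mathbb P)$ may be taken finite. If $J$ lies $j\ge1$ generations below $Q$, then
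\begin{equation}\label{deep}
\dist(J,\partial Q)\ge4^{j-1}\ell_J.
\end{equation}

For $x,y\in Q$ put $D_Q(x)=\dist(x,\partial Q)$ and $D_Q(x,y)=\min(D_Q(x),D_Q(y))$. Let $N_Q(x,t)$ be the number of scales in $[t,D_Q(x)]$ that are regular at $x$.

\begin{lem}\label{capture}
There are constants $\mathbf r$ and $C_1$ with the following properties.
\begin{enumerate}
\item If $\tau\ge t_0$ is regular at $x$, then $B(x,2\tau)$ lies in a good cube of side $2^{\mathbf r}\tau$.
\item If $Q$ is a cube of the tree, $x\in Q$, and $t\ge t_0$ is a scale, then the probability that $B(x,t)$ lies in no grandchild of $Q$ is $\lesssim2^{-N_Q(x,t)/8}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tau\geq t_0$ be regular at $x$ and put $\ell=2^{\mathbf r}\tau$. Let $\xi$ be distributed as above, with $\ell_0\ge\ell$; for (1) take $\ell_0=\ell$. Let $I_\tau\in\xi+\mathcal D$ be the cube of side $\ell$ containing $x$, and let $z$ be $x$ rounded down to $t_0\mathbb Z^n$. The binary digits of $z-\xi$ in the places $t_0,\dots,\ell_0/2$ are independent and uniform. The lower corner of $I_\tau$ is $z$ minus the part of this expansion below the place $\ell$.

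For $j\ge\mathbf r$ with $2^{-j}\ell\ge t_0$, define $I_{\tau,j}$ in the same way, but keep only the places $\ell/2,\dots,2^{-j}\ell$. It is a translate of $I_\tau$ by less than $2^{-j}\ell$. Let $\mathcal E_{\tau,j}$ be the event that
\[
\mu(\partial_{2^{1-j}\ell}I_{\tau,j})>2^{-j/2}\mu(B(x,2\ell))\quad\text{for }\mu=\sigma\text{ or }\mu=\omega,
\]
or that $j=\mathbf r$ and $\dist(x,\partial I_{\tau,j})\le4\tau$. This event depends only on the digits kept. By Chebyshev's inequality it has probability at most $C_n2^{-j/2}$. Fix $\mathbf r$ so that $\sum_{j\ge\mathbf r}C_n2^{-j/4}\le\frac12$. If no $\mathcal E_{\tau,j}$ occurs, then $I_\tau\supset B(x,2\tau)$, and Lemma \ref{regular}(1) shows that $I_\tau$ is good for a suitable $C_1$. This proves (1).

Let $N=N_Q(x,t)$, and consider the regular scales $\tau\in[t,2^{-\mathbf r-2}D_Q(x)]$. There are at least $N-\mathbf r-3$ of them, and each has $4I_\tau\subset Q$. Suppose $B(x,t)$ lies in no child. Then for each such $\tau$ some $\mathcal E_{\tau,j}$ occurs. Let $\tau_1$ be the largest of these scales, and choose $j_1$ so that $\mathcal E_{\tau_1,j_1}$ occurs. Let $\tau_2$ be the largest one with $\tau_2\le2^{-j_1}\tau_1$, choose $j_2$, and continue until no scale is left.

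The sequence $(j_i)$ determines $(\tau_i)$ and satisfies $\sum j_i\ge N-\mathbf r-3$. The events $\mathcal E_{\tau_i,j_i}$ depend on disjoint sets of digits. So the probability that $B(x,t)$ lies in no child is at most
\[
\sum_{(j_i)}\prod_iC_n2^{-j_i/2}\le2^{-(N-\mathbf r-3)/4}\sum_{m\ge0}\Big(\sum_{j\ge\mathbf r}C_n2^{-j/4}\Big)^m\lesssim2^{-N/4}.
\]
Now let $\tau$ be a median of the $N$ regular scales. Apply this bound first to $B(x,\tau)$ in $Q$, and then to $B(x,t)$ in the child that contains $B(x,\tau)$. This gives (2).
\end{proof}

From now on we work on $\R^n\times\Omega$, with the measures $\sigma\times\mathbb P$ and $\omega\times\mathbb P$. A \emph{node} of generation $i$ is a set $Q\times\Omega'$, where $\Omega'$ prescribes $\xi_0,\dots,\xi_{i-1}$ and $Q$ is one of the resulting cubes of generation $i$. The nodes form a finite tree under inclusion.

A node and its cube are denoted by the same letter. We write $|Q|_\sigma=\mathbb P(\Omega')\sigma(Q)$ for the measure of the node, while $\sigma(Q)$, $2Q$ and $\ell_Q$ refer to the cube. We also put $m_Q=\mathbb P(\Omega')\omega^\circ(Q)$. The children of $Q$ form the set $\ch(Q)$, its descendants $j$ generations down form $\ch^j(Q)$, and its parent is $\widehat Q$. Note that $\sum_{L\in\ch(Q)}m_L\le m_Q$.

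Let $E_Qu$ be the average of $u$ over the node $Q$, in the measure appropriate to $u$. We abbreviate $\one_Q(u-E_Qu)$ to $(1-E_Q)u$. The operators
\[
\Delta_Q=(1-E_Q)-\sum_{L\in\ch(Q)}(1-E_L)
\]
are mutually orthogonal projections, $\sum_{J\subset Q}\Delta_J=1-E_Q$, and $\Delta_Qu$ is constant on each child of $Q$.

We use the Carleson embedding theorem, valid for any measure on a tree, in the following form. If $c_J\geq0$ and $\sum_{J\subset R}c_J\le C|R|_\sigma$ for all $R$, then
\begin{equation}\label{CET}
\sum_Jc_J(f^*_J)^2\le4C\|f\|^2,\qquad\text{where } f_J^*=\max_{R\supset J}|E_Rf|.
\end{equation}

\begin{lem}\label{level}
Let $\nu_Q,w_Q\ge0$ be given on a finite tree with root $R$. Suppose $\sum_{L\in\ch(Q)}\nu_L\le\nu_Q$ and $\sum_{J\subset Q}w_J\le2w_Q$ for all $Q$. Then for every $\vartheta>0$,
\[
\sum_{Q:\,0<\nu_Q\le4w_Q}(\nu_Q/w_Q)^\vartheta\nu_Q\lesssim_\vartheta\nu_R.
\]
\end{lem}

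\begin{proof}
Fix a scale $\lambda\le4$ and consider the nodes with $\lambda/2<\nu_Q/w_Q\le\lambda$. Over these nodes, $\sum\nu_Q\le\lambda\sum w_Q\le2\lambda\sum_{\text{maximal}}w_Q\le4\nu_R$. Multiply by $\lambda^\vartheta$ and sum over $\lambda$.
\end{proof}

\subsection{Two positive estimates}
Let $\mathsf h(x,y)=|x-y|^{-d}\one_{\{|x-y|\ge t_0\}}$, so that $|K|\lesssim\mathsf h$. Let $\mathsf p_Q(x,y)$ be the probability that $x,y$ lie in no common grandchild of $Q$. By Lemma \ref{regular}(2), there is a constant $0<\gamma\le\min(\frac18,s)$ such that
\begin{equation}\label{gain}
a(x,t)\,2^{-N_Q(x,t)/32}\lesssim(t/D_Q(x))^{2\gamma}\qquad\text{for all scales }t.
\end{equation}

\begin{lem}\label{positive}
For every node $Q$, the kernel
\[
\mathsf k_Q(x,y)=\mathsf h(x,y)\,\mathsf p_Q(x,y)^{1/4}\Big(\frac{D_Q(x,y)}{|x-y|}\Big)^{\gamma}\one_{\{|x-y|\le D_Q(x,y)\}},\qquad x,y\in Q,
\]
has norm $\lesssim1$ from $L^2(\sigma)$ to $L^2(\omega)$. Moreover, the function on the node $Q$ given by
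\[
\Psi_Q(x,\xi)=\int_{2Q}\mathsf h(x,y)\Big(\frac{\ell_Q}{|x-y|}\Big)^\gamma\one_{\{x,y\text{ lie in no common child of }Q\}}\,d\sigma(y)
\]
satisfies $\|\Psi_Q\|^2\lesssim|Q|_\sigma$.
\end{lem}

\begin{proof}
Consider the part of $\mathsf k_Q$ where $t/2\le|x-y|<t$ and $2^{i-1}t\le D_Q(x)<2^it$, with $i\ge0$. Tile by cubes $I$ of side $t$. In each $I$ choose, among the relevant points $x$, a point $x_I$ minimizing $N_Q(x,2t)$. By Lemma \ref{capture} and \eqref{gain}, the Hilbert--Schmidt norm of this part on $I\times3I$ is
\[
\lesssim2^{\gamma i}a(x_I,2t)\,2^{-N_Q(x_I,2t)/32}\lesssim2^{-\gamma i}.
\]
So this part has norm $\lesssim2^{-\gamma i}$. On its support $D_Q(x)\approx D_Q(y)\approx2^it$. For fixed $i$ these layers have bounded overlap as $t$ varies, so the sum over $t$ obeys the same bound. Now sum over $i$.

For $\Psi_Q$, take first the $y\in Q$ with $|x-y|\le D_Q(x,y)$. By Minkowski's inequality, their contribution has $L^2(\mathbb P)$ norm $\lesssim\int\mathsf k_Q(x,y)(\ell_Q/D_Q(y))^\gamma\one_{\{D_Q(y)\ge t_0\}}\,d\sigma(y)$. The function to which $\mathsf k_Q$ is applied here has squared norm $\lesssim\sigma(Q)$, by \eqref{good} and $2\gamma<\frac12$. All other $y$ satisfy $\dist(y,\partial Q)\le2|x-y|$. By \eqref{scale} and \eqref{good}, those with $|x-y|\approx t$ contribute $\lesssim(t/\ell_Q)^{1/4-\gamma}\sigma(Q)^{1/2}$ in $L^2(\omega)$. Sum over $t\lesssim\ell_Q$.
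\end{proof}

\section{Form splittings}\label{Ssplit}

Let $T$ act on $\R^n\times\Omega$ separately for each $\xi$. For a node $Q$ put
\[
T_Q=\one_QT\one_Q,\qquad\Gamma_Q=T_Q-\sum_{L\in\ch(Q)}T_L,\qquad\Gamma_Q^0=(1-E_Q)\Gamma_Q(1-E_Q).
\]
Thus $T_Q=\sum_{J\subset Q}\Gamma_J$. We write $\Gamma_Q1$ for $\Gamma_Q$ applied to the constant function. For $E\subset\R^n$, $T\one_E$ denotes the function $\int_EK(x,y)\,d\sigma(y)$ of $x$ alone. A function is \emph{deterministic} if it does not depend on $\xi$.

\subsection{Atoms}
Let $\mathsf V_{Q,j}(u)=\sum_{J\in\ch^j(Q)}\|(1-E_J)u\|^2$. Expand $(1-E_Q)u_Q=\sum_j\sum_{J\in\ch^j(Q)}\Delta_Ju_Q$ and use orthogonality for each fixed $j$. This gives
\begin{equation}\label{bessel}
\Big\|\sum_Q(1-E_Q)u_Q\Big\|\le\sum_{j\ge0}\Big(\sum_Q\mathsf V_{Q,j}(u_Q)\Big)^{1/2}.
\end{equation}
Call $u$ an \emph{atom} on $Q$ if $\mathsf V_{Q,j}(u)\lesssim2^{-2\gamma j}|Q|_\sigma$ for all $j\ge0$. Since $\sum_L|L|_\sigma|E_Lf-E_{\widehat L}f|^2\le\|f\|^2$, any family of atoms $u_L$ satisfies
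\begin{equation}\label{atoms}
\Big\|\sum_L(E_Lf-E_{\widehat L}f)(1-E_L)u_L\Big\|\lesssim\|f\|.
\end{equation}

The functions $\Gamma_Q1$ and $T\one_{2Q\setminus Q}$ are atoms on $Q$. Indeed, both are $\lesssim\Psi_Q$ on $Q$. On a child $L$ the first one equals $T\one_{Q\setminus L}$. So by \eqref{deep} and the kernel estimates, both have oscillation $\lesssim2^{-\gamma j}\inf_J\Psi_Q$ on each $J\in\ch^j(Q)$ with $j\ge2$. Lemma \ref{positive} now applies. It also gives $\|\Gamma_Q1\|^2\lesssim|Q|_\sigma$.

\subsection{The cancellative form}

\begin{prop}\label{cancel}
Let $Q$ be a node, and let $f$ be deterministic and vanish on $\partial_{\eta\ell_Q}Q$. Then $\|\sum_{J\subset Q}\Gamma^0_Jf\|\le C_\eta\|\one_Qf\|$.
\end{prop}

\begin{proof}
We may assume that $f$ vanishes off the cube $Q$. In $\Gamma_Qf$, the pairs with $|x-y|\le D_Q(x,y)$ are controlled by $\mathsf k_Q$. The other pairs have $|x-y|\ge\eta\ell_Q/2$ and are controlled by \eqref{scale}. Together with the bound for $\Gamma_Q1$, this handles the term $J=Q$.

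For $J\subsetneq Q$ with parent $R$, write
\[
\Gamma_J^0f=(1-E_J)\Gamma_J(f-E_Rf)-(E_Jf-E_Rf)(1-E_J)\Gamma_J1.
\]
The sum of the second terms is bounded by \eqref{atoms}. Put $\Gamma'_R=\sum_{J\in\ch(R)}\Gamma_J$. By \eqref{bessel}, it suffices to prove that for $j\geq0$,
\begin{equation}\label{goal}
\mathsf V_{R,j}\big(\Gamma_R'(f-E_Rf)\big)\lesssim2^{-\gamma j}\sum_{i\ge0}2^{-\gamma i/2}\sum_{I\in\ch^i(R)}\|\Delta_If\|^2,
\end{equation}
because each $I$ occurs for at most one pair $(R,i)$ with a given $i$.

We condition on the event defining $R$. The kernel of $\Gamma_R'$ is $K\kappa$, where $\kappa(x,y)$ is the indicator that $x,y$ lie in a common child but in no common grandchild of $R$. If $\kappa(x,y)\neq0$, then $|x-y|\le D_R(x,y)$. With $\|\cdot\|_{\mathbb P}$ denoting the norm of $L^2(\mathbb P)$, we therefore have
\begin{equation}\label{kappa}
\mathsf h(x,y)\|\kappa(x,y)\|_{\mathbb P}^{1/2}\le\Big(\frac{|x-y|}{D_R(x,y)}\Big)^\gamma\mathsf k_R(x,y).
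\end{equation}
Let $h$ be deterministic. For $j\geq3$, \eqref{deep} shows that the oscillation of $\Gamma'_Rh$ on $J\in\ch^j(R)$ is $\lesssim2^{-\gamma j}\inf_J\int\mathsf h\kappa|h|\,d\sigma$. Hence by Lemma \ref{positive},
\begin{equation}\label{output}
\mathsf V_{R,j}(\Gamma_R'h)\lesssim2^{-2\gamma j}\|h\|^2,\qquad j\ge0.
\end{equation}

Now fix an outcome $\xi'$ and an integer $i\ge1$. Suppose that $h$ is supported on the cubes $I$ that lie $i$ generations below $R$ in this outcome, and has $\sigma$-mean zero on each of them. We claim that
\begin{equation}\label{input}
\|\Gamma'_Rh\|\lesssim2^{-\gamma i}\|h\|.
\end{equation}
Let $y,y'\in I$. If $\dist(x,I)<2^i\ell_I$, then $|x-y|\lesssim2^{-i}D_R(y)$ by \eqref{deep}. So \eqref{kappa} gives $\|K\kappa(x,y)\|_{\mathbb P}\lesssim2^{-\gamma i}\mathsf k_R(x,y)$.

Suppose instead that $\dist(x,I)\ge2^i\ell_I$. If $\kappa(x,y)\ne\kappa(x,y')$, then some child or grandchild of $R$ contains $x$ and exactly one of $y,y'$. This cube has side at least $2^i\ell_I$. Thus one of two random grids separates $y$ from $y'$ at the scale $2^i\ell_I$, an event of probability $\lesssim2^{-i}$. It follows that
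\[
\|\kappa(x,y)-\kappa(x,y')\|_{\mathbb P}\lesssim2^{-i/4}\big(\|\kappa(x,y)\|_{\mathbb P}^{1/2}+\|\kappa(x,y')\|_{\mathbb P}^{1/2}\big).
\]
With \eqref{kappa} and the smoothness of $K$, this yields
\[
\|K\kappa(x,y)-K\kappa(x,y')\|_{\mathbb P}\lesssim2^{-\gamma i}\big(\mathsf k_R(x,y)+\mathsf k_R(x,y')\big).
\]
In this second case we use the mean zero of $h$ on $I$, and average over $y'\in I$ with respect to $\sigma$. The two cases together give $\|\Gamma_R'h(x)\|_{\mathbb P}\lesssim2^{-\gamma i}\int\mathsf k_R(x,y)(|h|+\bar h)\,d\sigma$, where $\bar h$ is the average of $|h|$ on each $I$. This proves \eqref{input}.

Finally, for each fixed $\xi'$ we have $f-E_Rf=\sum_ih_i$ on the cube $R$, where $h_i=\sum_{I\in\ch^i(R)}\Delta_If(\cdot,\xi')$. Because $f$ is deterministic, $h_i$ has the cancellation required in \eqref{input}. By \eqref{output} and \eqref{input}, $\mathsf V_{R,j}(\Gamma_R'h_i)\lesssim2^{-\gamma(i+j)}\|h_i\|^2$. Sum over $i$ by Cauchy--Schwarz and average over $\xi'$ to obtain \eqref{goal}.
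\end{proof}

\subsection{The model operator}

\begin{dfn}
A \emph{symbol} is a family of functions $\varphi_Q$ supported on the nodes $Q$, with $\|\varphi_Q\|^2\lesssim|Q|_\sigma$, such that for every node $Q$ and every $f\in L^2(\sigma\times\mathbb P)$,
\[
\Big\|\sum_{J\subset Q}E_Jf\,(\varphi_J-\Gamma_J1)\Big\|\lesssim\|f\|.
\]
A \emph{dual symbol} $\varphi_Q^*$ is defined in the same way for $T^*$.
\end{dfn}

Given a symbol and a dual symbol, define $A_Q$ and $S_Q=\sum_{J\subset Q}A_J$ by
\begin{equation}\label{model}
\langle A_Qf,g\rangle=E_Qf\,\langle\varphi_Q,g\rangle+\overline{E_Qg}\,\langle f,\varphi_Q^*\rangle-E_Qf\,\overline{E_Qg}\,\langle\Gamma_Q1,1\rangle.
\end{equation}
Then $\|A_Q\|\lesssim1$. The same formula with $\Gamma_Q1$ and $\Gamma_Q^*1$ in place of $\varphi_Q$ and $\varphi_Q^*$ represents $\Gamma_Q-\Gamma_Q^0$. So Proposition \ref{cancel} gives
\begin{equation}\label{compare}
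\|(T_Q-S_Q)f\|\le C_\eta\|\one_Qf\|\qquad\text{if $f$ is deterministic and vanishes on }\partial_{\eta\ell_Q}Q.
\end{equation}

\begin{lem}\label{transfer}
For every node $Q$ there is $f$ supported on $Q$ with $|E_Qf|\gtrsim1$ and $\|f\|^2+\|S_Qf\|^2\lesssim|Q|_\sigma$. The same holds for $S_Q^*$ and $\omega$.
\end{lem}

\begin{proof}
Let $\eta$ be a small constant. If $2\eta\ell_Q<t_0$, there are $O(\log\frac1\eta)$ generations below $Q$. Then $\|S_Q\|\lesssim\log\frac1\eta$ and we take $f=\one_Q$.

Otherwise let $f=\chi b_Q$. Here $0\le\chi\le1$ has Lipschitz constant $(\eta\ell_Q)^{-1}$, vanishes on $\partial_{\eta\ell_Q}Q$, and equals $1$ off $\partial_{2\eta\ell_Q}Q$. By \eqref{good}, $|E_Qf|\ge c_{\mathbf b}-CC_{\mathbf b}\eta^{1/4}\ge c_{\mathbf b}/2$ for small $\eta$. The commutator $[T_Q,\chi]$ has kernel $\lesssim(\eta\ell_Q)^{-1}|x-y|^{1-d}$ on $Q\times Q$, and hence norm $\lesssim\eta^{-1}$ by \eqref{scale}. So $\|T_Qf\|^2\lesssim|Q|_\sigma$, and \eqref{compare} finishes the proof.
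\end{proof}

This is the only use of $\mathbf b$ and $\mathbf b^*$.

\subsection{Symbols for smooth kernels}
If $u_Q$ are atoms and $r_Q=(1-E_Q)u_Q$, then
\begin{equation}\label{newsymbol}
\varphi_Q=\Gamma_Q1+r_Q-\sum_{L\in\ch(Q)}r_L
\end{equation}
is a symbol. This follows from \eqref{atoms} and the summation by parts
\[
\sum_{J\subset Q}E_Jf\,(\varphi_J-\Gamma_J1)=E_Qf\,r_Q+\sum_{L\subsetneq Q}(E_Lf-E_{\widehat L}f)\,r_L.
\]
For a polynomial $p$, let $|p|_Q=\ell_Q\sup_Q\sum_i|\partial_ip|$.

\begin{prop}\label{smoothsym}
In case (1) of Theorem \ref{main} there is a symbol such that, on each child $L$ of $Q$, $\varphi_Q=|Q|_\sigma^{1/2}q_L$ for a polynomial $q_L$ of degree at most $k$. Moreover,
\begin{equation}\label{qL}
\sum_{L\in\ch(Q)}\Big(\frac{\ell_Q}{\ell_L}\Big)^{2\gamma}m_L|q_L|_L^2\lesssim1,\qquad m_Q|q_L|_L^2\lesssim\Big(\frac{\ell_Q}{\ell_L}\Big)^{2d}.
\end{equation}
\end{prop}

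\begin{proof}
Let $\mathrm R_Q=\ell_Q^s\int_{(2Q)^c}|y-c_Q|^{-d-s}d\sigma(y)$, and split this integral into annuli. Using \eqref{good} with $M<d+s$, and then \eqref{A2} with $s>d$, we get
\begin{equation}\label{tail}
\mathrm R_Q\lesssim\sigma(Q)\ell_Q^{-d},\qquad \mathrm R_Q\,\omega(Q)\lesssim\ell_Q^d,\qquad\text{hence}\quad\mathrm R_Q^2|Q|_\omega\lesssim|Q|_\sigma.
\end{equation}
Let $p_Q$ be the Taylor polynomial of degree $k$ of $T\one_{(2Q)^c}$ at $c_Q$, and put $v_Q=T\one_{(2Q)^c}-p_Q$. On $Q$ we have $\ell_Q^j|\nabla^jv_Q|\lesssim\mathrm R_Q$ for $j\le k$. The oscillation of $v_Q$ on a cube $J\subset Q$ is $\lesssim(\ell_J/\ell_Q)^\gamma\mathrm R_Q$. Thus $v_Q$ is an atom, and so is $u_Q=T\one_{Q^c}-p_Q=T\one_{2Q\setminus Q}+v_Q$.

Define $\varphi_Q$ by \eqref{newsymbol}. On a child $L$ it equals, up to a constant,
\[
T\one_{Q\setminus L}+(T\one_{Q^c}-p_Q)-(T\one_{L^c}-p_L)=p_L-p_Q.
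\]
This is the Taylor polynomial at $c_L$ of $T\one_{2Q\setminus2L}+v_Q$. Consequently
\[
|p_L-p_Q|_L\lesssim\Big(\frac{\ell_L}{\ell_Q}\Big)^\gamma\big(\inf_L\Psi_Q+\mathrm R_Q\big)\qquad\text{and}\qquad|p_L-p_Q|_L\lesssim\frac{\sigma(Q)}{\ell_L^d}.
\]
The first bound, with Lemma \ref{positive} and \eqref{tail}, gives the first estimate in \eqref{qL}. The second bound, with \eqref{A2}, gives the other.
\end{proof}

\section{The stopping form}\label{Sstop}

This section is needed only for case (2). Energy stopping times go back to \cite{NTV3,LSU}. Steps 2 and 3 below correspond to the stopping form of \cite{Lac} and the functional energy of \cite{LSSU,SSU1}.

\begin{prop}\label{energysym}
In case (2) of Theorem \ref{main} there is a symbol such that $\varphi_Q$ is constant on each child of $Q$.
\end{prop}

\begin{proof}
Let $\varphi^1$ be the symbol \eqref{newsymbol} built from the atoms $T\one_{2Q\setminus Q}$. On a child $L$ of $Q$, it differs by a constant from $u_L=(1-E_L)T\one_{2Q\setminus2L}$. We will find functions $\psi_J\in\ran\Delta_J$ with $\|\psi_J\|^2\lesssim|J|_\sigma$ such that, for every $Q$,
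\begin{equation}\label{stopgoal}
\Big\|\sum_{L\subsetneq Q}E_{\widehat L}f\,u_L-\sum_{J\subset Q}E_Jf\,\psi_J\Big\|\lesssim\|f\|.
\end{equation}
Then $\varphi_Q=\varphi^1_Q-\sum_{L\in\ch(Q)}u_L+\psi_Q$ is the required symbol.

Let $x$ denote the identity map, and put $\delta_J=\|\Delta_Jx\|^2$ and $\nu_R=\sum_{J\subset R}\delta_J=\|(1-E_R)x\|^2$, with Euclidean norms. Define
\[
\mathrm P_L=\int_{2\widehat L\setminus2L}\frac{d\sigma(y)}{|y-c_L|^{d+1}},\qquad\mathrm Y(J,R)=\sum_{J\subset L\subsetneq R}\mathrm P_L.
\]
On $L$, the function $u_L$ has Lipschitz constant $\lesssim\mathrm P_L$. Subtracting its linear Taylor polynomial on $J\subset L$ leaves a function with Lipschitz constant $\lesssim\mathrm P_L(\ell_J/\ell_L)^{s-1}$ on $J$. Hence
\begin{equation}\label{mono}
\|\Delta_Ju_L\|\lesssim\mathrm P_L\big(\delta_J^{1/2}+(\ell_J/\ell_L)^{s-1}\nu_J^{1/2}\big).
\end{equation}
The sets $2\widehat L\setminus2L$ along a chain are disjoint, so $\mathrm Y(J,R)\lesssim\int_{2R}(\ell_J+|y-c_J|)^{-d-1}d\sigma$. Apply the energy condition in $2R$ for each outcome, and use \eqref{good}. For disjoint nodes $J\subset R$ we obtain
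\begin{equation}\label{energy}
\sum_J\nu_J\mathrm Y(J,R)^2\le C_2|R|_\sigma.
\end{equation}

Let $\mathcal F$ be the stopping family that starts at the root, in which the $\mathcal F$-children of $F$ are the maximal $J\subsetneq F$ with $\nu_J\mathrm Y(J,F)^2>2C_2|J|_\sigma$. By \eqref{energy}, $\sum_{F\subset R}|F|_\sigma\le2|R|_\sigma$ for all $R$. Let $F(J)$ be the smallest member of $\mathcal F$ containing $J$, and put $\mathrm Y_J=\mathrm Y(J,F(J))$. Then
\begin{equation}\label{incorona}
\nu_J\mathrm Y_J^2\le2C_2|J|_\sigma.
\end{equation}
Set $\psi_J=\sum_{J\subset L\subsetneq F(J)}\Delta_Ju_L$. By \eqref{mono} and \eqref{incorona}, $\|\psi_J\|^2\lesssim|J|_\sigma$. For $J\subset Q$, the $\Delta_J$-component of the function in \eqref{stopgoal} is
\[
-E_Jf\sum_{Q\subset L\subsetneq F(J)}\Delta_Ju_L\ +\sum_{\substack{J\subset L\subsetneq F(J)\\L\subsetneq Q}}(E_{\widehat L}f-E_Jf)\Delta_Ju_L\ +\sum_{F(J)\subset L\subsetneq Q}E_{\widehat L}f\,\Delta_Ju_L.
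\]
We bound the three square sums over $J$ in turn.

\emph{Step 1.} The first term occurs only if $F(J)=F(Q)$. It then equals $-E_Jf\,\Delta_Ju$, where $u$ has Lipschitz constant $\lesssim\mathrm Y_Q$ on $Q$. If $R\subset Q$ and $F(R)=F(Q)$, then $\sum_{J\subset R}\|\Delta_Ju\|^2\lesssim\mathrm Y_R^2\nu_R\lesssim|R|_\sigma$. So \eqref{CET} applies.

\emph{Step 2.} Insert \eqref{mono} in the second term, and let $J^{(j)}$ be the $j$th ancestor of $J$. By \eqref{incorona}, the part containing $\nu_J$ contributes at most a multiple of
\[
\sum_{j\ge0}2^{-j(s-1)}\sum_J|J|_\sigma|E_{J^{(j+1)}}f-E_Jf|^2\le\sum_{j\ge0}2^{-j(s-1)}(j+1)\|f\|^2.
\]

For the part containing $\delta_J$, let $\mathcal G$ consist of $\mathcal F$ and all nodes $J$ with $\lfloor\log_2\mathrm Y_J\rfloor>\lfloor\log_2\mathrm Y_{\widehat J}\rfloor$, where $\log_20=-\infty$. List the members of $\mathcal G$ containing $J$ as $G_0(J)\subset G_1(J)\subset\cdots$, and continue the list by repeating the root. On each set $\{J:G_0(J)=G\}$, the number $\mathrm Y_J$ varies by at most a factor $2$. By \eqref{incorona}, $\delta_J\mathrm Y_J^2$ restricted to such a set satisfies the Carleson condition. Restricted to $\{J:G_{i+1}(J)=G\}$, it therefore does so with constant $\lesssim i+2$.

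Group the nodes $L$ with $J\subset L\subsetneq F(J)$ by the least $i$ such that $G_0(L)=G_i(J)$. In the $i$th group we have $\sum\mathrm P_L\le2^{1-i}\mathrm Y_J$ and $\widehat L\subset G_{i+1}(J)$. Let $f_{G,i}$ be the sum of $\Delta_If$ over those $I$ with $G\in\{G_0(I),\dots,G_{i+1}(I)\}$. Then $\sum_G\|f_{G,i}\|^2\le(i+2)\|f\|^2$. If $G=G_{i+1}(J)$ and $J\subset R\subset G$, then $E_Rf-E_Gf=E_Rf_{G,i}$. So in the $i$th group, $|E_{\widehat L}f-E_Jf|\le2(f_{G,i})_J^*$. By Cauchy--Schwarz and \eqref{CET}, the contribution is
\[
\lesssim\sum_i2^{-i}\sum_G\sum_{J:\,G_{i+1}(J)=G}\delta_J\mathrm Y_J^2\big((f_{G,i})^*_J\big)^2\lesssim\sum_i2^{-i}(i+2)^2\|f\|^2.
\]

\emph{Step 3.} For $F\in\mathcal F$ with $\mathcal F$-parent $F'$, let $g_F=\sum_{F\subset L\subsetneq F'}\mathrm P_L|E_{\widehat L}f|$. By \eqref{mono}, the third term has norm
\[
\lesssim\sum_{F\supset J}g_F\big(\delta_J^{1/2}+(\ell_J/\ell_F)^{s-1}\nu_J^{1/2}\big).
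\]
We may discard those $F$ with $\nu_F=0$. We first show that
\begin{equation}\label{gF}
\sum_Fg_F^2\nu_F\lesssim\|f\|^2.
\end{equation}
Since $g_F\le\mathrm Y(F,F')f^*_{\widehat F}$, this follows from \eqref{CET} once $\sum_{F\subsetneq R}\nu_F\mathrm Y(F,F')^2\lesssim|R|_\sigma$. For those $F$ with $F'=F(R)$, write $\mathrm Y(F,F')=\mathrm Y(F,R)+\mathrm Y_R$ and use \eqref{energy} and \eqref{incorona}. For the others, use \eqref{energy} and the packing of $\mathcal F$.

Since $\sum_{J\subset F}(\ell_J/\ell_F)^{s-1}\nu_J\lesssim\nu_F$, Cauchy--Schwarz and \eqref{gF} bound the part containing $\nu_J$. It remains to estimate $\sum_J\delta_J(\sum_{F\supset J}g_F)^2$.

Put $\rho_R=\nu_R/(n\ell_R^2m_R)\le1$, with $0/0=0$. Consider the children $L$ of $R$ with $\ell_L=2^{-j}\ell_R$. They satisfy $\ell_L\mathrm P_L\lesssim2^{-\gamma j}\inf_L\Psi_R$ and $\mathrm P_L\lesssim\sigma(R)\ell_L^{-d-1}$. By Lemma \ref{positive} and \eqref{A2}, the sum of $\mathrm P_L^2\nu_L$ over these children is $\lesssim\min(2^{-2\gamma j},2^{2(d+1)j}\rho_R)|R|_\sigma$. So for some constant $\vartheta>0$,
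\begin{equation}\label{rhogain}
\sum_{L\in\ch(R)}\mathrm P_L^2\nu_L\lesssim\rho_R^{2\vartheta}|R|_\sigma.
\end{equation}
Let $\lambda_F=\min(1,\sum_{F\subsetneq R\subset F'}\rho_R^\vartheta)$. By Lemma \ref{level}, for every node $I$,
\[
\sum_{F\subset I}\lambda_F\nu_F\le\nu_I+\sum_{R\subset I}\rho_R^\vartheta\nu_R\lesssim\nu_I.
\]
The dual of the Carleson embedding theorem, for the measure $\{\delta_J\}$ on the set of nodes, now gives
\[
\sum_J\delta_J\Big(\sum_{F\supset J}g_F\Big)^2\lesssim\sum_F\frac{g_F^2\nu_F}{\lambda_F}.
\]
The terms with $\lambda_F=1$ are covered by \eqref{gF}. If $\lambda_F<1$, Cauchy--Schwarz gives
\[
g_F^2/\lambda_F\le\sum_{F\subset L\subsetneq F'}\mathrm P_L^2\,\rho_{\widehat L}^{-\vartheta}\,|E_{\widehat L}f|^2.
\]
By \eqref{rhogain}, these terms sum to $\lesssim\sum'\rho_R^\vartheta|R|_\sigma|E_Rf|^2$. Here $\sum'$ runs over the nodes $R$ with $\sum_{R\subset I\subset F(R)}\rho_I^\vartheta<1$. Within each $\mathcal F$-corona we have $\sum'\rho_R^\vartheta\one_R\le1$. So \eqref{CET} applies once more, and \eqref{stopgoal} is proved.
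\end{proof}

\section{Tree operators and resolvents}\label{Sres}

\subsection{Tree operators}
We now isolate the structure of the model. Let $\mathcal P$ be the space of polynomials of degree at most $k$. Consider a finite rooted tree and Hilbert spaces $X=\bigoplus_QX_Q^\circ$ and $Y=\bigoplus_QY_Q^\circ$. Let $\one_Q$ be the projection onto $X_Q=\bigoplus_{J\subset Q}X^\circ_J$ or onto $Y_Q=\bigoplus_{J\subset Q}Y^\circ_J$.

A \emph{tree operator} consists of operators $A_Q=\one_QA_Q\one_Q:X\to Y$ with $\|A_Q\|\lesssim1$, and linear maps $\jmath:\mathcal P\to X$ and $\iota:\mathcal P\to Y$. Writing $\jmath_Q=\one_Q\jmath$ and $\iota_Q=\one_Q\iota$, we require
\begin{equation}\label{rank}
\one_L\ran A_Q\subset\iota_L\mathcal P,\qquad\one_L\ran A_Q^*\subset\jmath_L\mathcal P\qquad\text{for }L\in\ch(Q).
\end{equation}
Put $S_Q=\sum_{J\subset Q}A_J$, and let $S$ be this sum at the root. For $y\in Y_Q$ define
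\[
[y]_Q^2=\langle(1+S_QS_Q^*)^{-1}y,y\rangle=\inf_{x\in X_Q}\big(\|y-S_Qx\|^2+\|x\|^2\big)=\sup_{g\in Y_Q}\frac{|\langle y,g\rangle|^2}{\|g\|^2+\|S_Q^*g\|^2}.
\]
We call $y$ \emph{testable} if $\|y\|\lesssim[y]_Q$, with a constant that is uniform over the vectors under discussion. Vectors in $X_Q$ are treated in the same way, with $S_Q^*$ in place of $S_Q$. Lemma \ref{transfer} says that constants are testable for the model.

\begin{dfn}
The target side is \emph{accretive} if every vector of $\iota_Q\mathcal P$ is testable, for every $Q$.

The target side is \emph{polynomial} if $k\geq1$ and the following hold. Each node carries a cube, which contains the cubes of its children, and $\ell_L\le\ell_Q/4$ for $L\in\ch(Q)$. Each node also carries a number $m_Q\ge\sum_{L\in\ch(Q)}m_L$, $m_Q\geq0$. Moreover:
\begin{enumerate}
\item[(P1)] $\iota_Q1$ is testable.
\item[(P2)] $\nu_Q(p):=\inf_{c\in\mathbb C}\|\iota_Q(p-c)\|^2\le m_Q|p|_Q^2$ for $p\in\mathcal P$.
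\item[(P3)] For $L\in\ch(Q)$ we have $\one_LA_Qx-\langle x,e_Q\rangle\iota_Lq_L\in\mathbb C\iota_L1$. Here $e_Q\in\mathbb C\jmath_Q1$, $\|e_Q\|\le1$, and the polynomials $q_L\in\mathcal P$ satisfy \eqref{qL}.
\end{enumerate}
The same terms apply to the domain side, by passing to adjoints.
\end{dfn}

\begin{thm}\label{treeTb}
If each side of a tree operator is accretive or polynomial, then $\|S\|\lesssim1$. The bound depends only on $n,k,d,\gamma$ and the constants in the definitions above.
\end{thm}

\subsection{Two accretive sides}
The next lemma is a form of the Culiuc--Treil theorem \cite{CuTr}, and we follow their interpolation argument. Let $H=X\oplus Y$, $H_Q=X_Q\oplus Y_Q$ and $H_Q^\circ=X_Q^\circ\oplus Y_Q^\circ$. A family of subspaces $\mathcal U_Q\subset H_Q$ is \emph{nested} if $\one_L\mathcal U_Q\subset\mathcal U_L$ for $L\in\ch(Q)$.

\begin{lem}\label{CT}
Let $\mathcal U_Q$ be nested subspaces of dimension at most $N$, with orthogonal projections $\mathsf P_Q$. Let $\mathsf D_Q=\mathsf D_Q\one_Q$ be operators with $\sum_Q\|\mathsf D_Qf\|^2\le\|f\|^2$ for all $f\in H$. Then $\sum_Q\|\mathsf D_Q\mathsf P_Qf\|^2\le C_N\|f\|^2$.
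\end{lem}

\begin{proof}
Define $0\le\mathsf M_Q\le1$ on $\mathcal U_Q$ by $\langle\mathsf M_Qu,u\rangle=\sum_{J\subset Q}\|\mathsf D_Ju\|^2$. For $1\le t\le2$ let
\[
\Phi_Q=\min_{u\in\mathcal U_Q}\big(\|\one_Qf-u\|^2+t\langle\mathsf M_Qu,u\rangle\big).
\]
The minimizer is $u_Q(t)=(1+t\mathsf M_Q)^{-1}\mathsf P_Qf$. Nesting gives $\Phi_Q\ge\|\mathsf D_Qu_Q(t)\|^2+\sum_{L\in\ch(Q)}\Phi_L$. Hence $\sum_Q\|\mathsf D_Qu_Q(t)\|^2\le\|f\|^2$.

The function $\det(1+t\mathsf M_Q)\,u_Q(t)$ is a polynomial in $t$ of degree less than $N$, and its value at $0$ is $\mathsf P_Qf$. The determinant is at most $3^N$ on $[1,2]$. Therefore $\|\mathsf D_Q\mathsf P_Qf\|^2\le C_N\int_1^2\|\mathsf D_Qu_Q(t)\|^2dt$. Now sum over $Q$.
\end{proof}

\begin{prop}\label{both}
Theorem \ref{treeTb} holds when both sides are accretive.
\end{prop}

\begin{proof}
Let $\mathcal A_Q(x,y)=(-A_Q^*y,A_Qx)$, which is skew-adjoint on $H$. Let $Z_Q=1+\sum_{J\subset Q}\mathcal A_J$ on $H_Q$, and let $Z$ be this operator at the root. Then $\|Z_Q^{-1}(x,y)\|^2=[x]_Q^2+[y]_Q^2$.

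The spaces $\mathcal V_Q=\jmath_Q\mathcal P\oplus\iota_Q\mathcal P$ are nested, of dimension at most $N=2\dim\mathcal P$. Our new testing functions are the elements of $\mathcal B_Q=Z_Q^{-1}\mathcal V_Q$. These spaces are also nested. Indeed, for $b\in\mathcal B_Q$ and $L\in\ch(Q)$, \eqref{rank} gives
\[
Z_L\one_Lb=\one_LZ_Qb-\one_L\mathcal A_Qb\in\mathcal V_L.
\]
Let $\mathsf P_Q^{\mathcal V}$ and $\mathsf P_Q^{\mathcal B}$ be the orthogonal projections. Accretivity means that $\|Z_Qb\|\lesssim\|b\|$ on $\mathcal B_Q$. Since $\|b\|^2=\operatorname{Re}\langle Z_Qb,\mathsf P_Q^{\mathcal V}b\rangle$, we obtain
\begin{equation}\label{angle}
\|b\|\lesssim\|\mathsf P_Q^{\mathcal V}b\|,\qquad b\in\mathcal B_Q.
\end{equation}
As $\dim\mathcal B_Q=\dim\mathcal V_Q$, there is a bounded projection $\mathbb F_Q$ onto $\mathcal B_Q$ along $\mathcal V_Q^\perp$. It is given by $\mathbb F_Q=(\mathsf P_Q^{\mathcal B}\mathsf P_Q^{\mathcal V}|_{\mathcal B_Q})^{-1}\mathsf P_Q^{\mathcal B}\mathsf P_Q^{\mathcal V}$. By \eqref{angle}, the operator being inverted has spectrum in an interval $[c,1]$ with $c>0$. The Cayley--Hamilton theorem therefore yields
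\begin{equation}\label{CH}
\mathbb F_Q=\sum_{j=1}^Nc_{j,Q}\,(\mathsf P_Q^{\mathcal B}\mathsf P_Q^{\mathcal V})^j,\qquad|c_{j,Q}|\lesssim1.
\end{equation}

Define
\[
\square_Q=(\one_Q-\mathbb F_Q)-\sum_{L\in\ch(Q)}(\one_L-\mathbb F_L),\qquad\triangle_Q=(\one_Q-\mathsf P^{\mathcal V}_Q)-\sum_{L\in\ch(Q)}(\one_L-\mathsf P^{\mathcal V}_L).
\]
The $\triangle_Q$ are mutually orthogonal projections. The vector $\square_Qf$ lies in $H_Q^\circ\oplus\bigoplus_L\mathcal B_L$ and is orthogonal to $\mathcal V_Q$. Its orthogonal projection onto $H_Q^\circ\oplus\bigoplus_L\mathcal V_L$ is $\triangle_Q(f-\mathbb F_Qf)$. So \eqref{angle} gives $\|\square_Qf\|\lesssim\|\triangle_Qf\|+\|\triangle_Q\mathbb F_Qf\|$. By \eqref{CH} and at most $2N$ applications of Lemma \ref{CT},
\begin{equation}\label{square}
\sum_Q\|\square_Qf\|^2\lesssim\|f\|^2.
\end{equation}

Let $R$ be a strict ancestor of $Q$. Then $\one_Q\ran\mathcal A_R\subset\mathcal V_Q$, so $\mathcal A_R\square_Qf=0$ by skew-adjointness. Hence
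\[
Z\square_Qf=Z_Q\square_Qf\in H_Q^\circ\oplus\bigoplus_{L\in\ch(Q)}\mathcal V_L,\qquad\|Z\square_Qf\|\lesssim\|\square_Qf\|.
\]
Construct $\mathbb F'_Q$ and $\square_Q'$ in the same way from $Z^*$. The last display shows that $\langle Z\square_Qf,\square'_Jg\rangle=0$ if $J\subsetneq Q$ or if $J$ is disjoint from $Q$. By symmetry the same holds if $J\supsetneq Q$.

Let $\mathbb F$ and $\mathbb F'$ be the projections at the root. Then $f=\mathbb Ff+\sum_Q\square_Qf$, and likewise for $g$. The vectors $Z\mathbb Ff$ and $Z^*\mathbb F'g$ lie in the space $\mathcal V$ of the root, so they are orthogonal to all the differences. Thus
\[
\langle Zf,g\rangle=\langle Z\mathbb Ff,\mathbb F'g\rangle+\sum_Q\langle Z\square_Qf,\square'_Qg\rangle,
\]
and \eqref{square} gives $\|Z\|\lesssim1$.
\end{proof}

\section{Degenerate polynomials}\label{Spoly}

In this section the target side is polynomial. For nodes $J\subset Q$ and $p\in\mathcal P$,
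\begin{equation}\label{twosided}
(\ell_J/\ell_Q)^k|p|_Q\lesssim|p|_J\le(\ell_J/\ell_Q)|p|_Q.
\end{equation}
Also $\sum_{L\in\ch(Q)}\nu_L(p)\le\nu_Q(p)$. We take side lengths to be scales, as they are in our application.

Let $W\subset\mathcal P$ be a subspace containing the constants. We measure how far $W$ is from being degenerate on $Q$ by
\[
\rho_Q(W)=\sup_{p\in W}\frac{\nu_Q(p)}{m_Q|p|_Q^2}\in[0,1],\qquad\text{with }0/0=0.
\]
Let $\theta=1/(4k)$.

\subsection{Estimates for the degeneracy}

\begin{lem}\label{rho}
There is a constant $\theta'>0$ such that for all $W$ and $Q$,
\[
\sum_{J\subset Q}\frac{\ell_J}{\ell_Q}\,\rho_J(W)^\theta m_J\lesssim\rho_Q(W)^\theta m_Q,\qquad\sum_{L\in\ch(Q)}\rho_L(W)^\theta m_L|q_L|_L^2\lesssim\rho_Q(W)^{\theta'}.
\]
\end{lem}

\begin{proof}
Choose an Auerbach basis $p_i$ of $W/\mathbb C$ for the norm $|\cdot|_Q$. The nodes $J\subset Q$ with $\ell_J=2^{-j}\ell_Q$ are disjoint. By \eqref{twosided} they satisfy $\rho_J(W)m_J\lesssim2^{2kj}\sum_i\nu_J(p_i)$. Summing over these nodes gives $\sum\rho_J(W)m_J\lesssim2^{2kj}\rho_Q(W)m_Q$. By H\"older's inequality,
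\[
\sum_{J\subset Q:\ \ell_J=2^{-j}\ell_Q}\rho_J(W)^\theta m_J\lesssim2^{j/2}\rho_Q(W)^\theta m_Q.
\]
This implies the first estimate. Together with \eqref{qL}, it bounds the second sum by a multiple of $\sum_j\min(2^{-2\gamma j},2^{(2d+1)j}\rho_Q(W)^\theta)$, which proves the second.
\end{proof}

\begin{lem}\label{dissipate}
Let $v\in\mathcal P\setminus W$ and $W'=W+\mathbb Cv$. Then
\[
\sum_{R\subset Q}\rho_R(W')^{\theta'}\nu_R(v)\lesssim\nu_Q(v)+\rho_Q(W)^\theta m_Q|v|_Q^2.
\]
\end{lem}

\begin{proof}
Put $d_R=\min_{u\in W}|v-u|_R>0$, $w_R=m_Rd_R^2$ and $\eta_R=\rho_R(W)m_R|v|_R^2$. By \eqref{twosided}, $\sum_{J\subset R}w_J\le2w_R$. By \eqref{twosided} and Lemma \ref{rho}, $\sum_{R\subset Q}\eta_R\lesssim\rho_Q(W)^\theta m_Q|v|_Q^2$. So we may discard the nodes with $\nu_R(v)\le16\eta_R$.

A minimizer $u$ for $d_R$ has $|u|_R\le2|v|_R$. Hence $\nu_R(v)\le2w_R+8\eta_R$, and the remaining nodes satisfy $\nu_R(v)\le4w_R$.

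Next let $p=cv+u$ with $u\in W$ and $|p|_R=1$. Then $|c|\le1/d_R$ and $|u|_R\le2|v|_R/d_R$. Hence $\rho_R(W')w_R\le2\nu_R(v)+8\eta_R$, and the remaining nodes satisfy $\rho_R(W')\le3\nu_R(v)/w_R$. Lemma \ref{level} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{treeTb}}
We argue by induction on the number of sides that are not assumed to be accretive. Proposition \ref{both} is the base case. In the inductive step we may assume, after taking adjoints, that the target side is polynomial. We will show that it is in fact accretive, and then the inductive hypothesis applies to $S$.

We prove, by downward induction on $\dim W$, that for all nodes $Q$ and all $v\in\mathcal P$,
\begin{equation}\label{HW}
\|\iota_Qv\|^2\lesssim[\iota_Qv]_Q^2+\rho_Q(W)^\theta m_Q|v|_Q^2.
\end{equation}
For $W=\mathbb C$ we have $\rho_Q(W)=0$, and \eqref{HW} is the desired accretivity.

If $v\in W$, then $\iota_Qv$ lies within distance $(\rho_Q(W)m_Q)^{1/2}|v|_Q$ of $\mathbb C\iota_Q1$, so \eqref{HW} follows from (P1). In particular \eqref{HW} holds for $W=\mathcal P$. Now fix $Q$ and $v\notin W$, and assume \eqref{HW} for $W'=W+\mathbb Cv$. Write $\rho_R=\rho_R(W')$.

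\emph{Step 1: a corona.} Let $\lambda\ge1$ be a constant to be chosen. No implied constant below depends on $\lambda$. Define
\[
\mathcal C=\Big\{J\subset Q:\sum_{J\subset R\subset Q}\rho_R^{\theta'}\le\lambda\Big\}.
\]
Then $Q\in\mathcal C$. Let $\mathcal L$ consist of the maximal nodes below $Q$ that are not in $\mathcal C$. Let $h\in Y_Q$ be obtained from $\iota_Qv$ by replacing $\iota_Lv$, for each $L\in\mathcal L$, by its projection onto $\mathbb C\iota_L1$. By Lemma \ref{dissipate},
\begin{equation}\label{happrox}
\|\iota_Qv-h\|^2=\sum_{L\in\mathcal L}\nu_L(v)\le\frac1\lambda\sum_{R\subset Q}\rho_R^{\theta'}\nu_R(v)\lesssim\frac1\lambda\big(\|\iota_Qv\|^2+\rho_Q(W)^\theta m_Q|v|_Q^2\big).
\end{equation}
We will show that
\begin{equation}\label{hgoal}
\|h\|\lesssim\|h-S_Qx\|+\lambda^{1/2}\|x\|,\qquad x\in X_Q.
\end{equation}
Together these give $\|\iota_Qv\|^2\lesssim\lambda[\iota_Qv]_Q^2+\lambda^{-1}(\|\iota_Qv\|^2+\rho_Q(W)^\theta m_Q|v|_Q^2)$. For a large constant $\lambda$ this implies \eqref{HW}.

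\emph{Step 2: enlarging the target.} We work on the tree $\mathcal C\cup\mathcal L$. For $L\in\mathcal L$, the whole of $X_L$ and $Y_L$ is now attached to the terminal node $L$.

To the target space at each node $J$ of this tree we add a copy of $\mathcal P$. It carries a Hilbert seminorm comparable to $(\rho_J^\theta m_J)^{1/2}|p|_J$, and we factor out the null vectors. Let $\zeta p$ be the vector equal to $p$ in every new summand, and put $\zeta_R=\one_R\zeta$. Thus $\zeta1=0$. Define
\[
\Xi_Rx=\sum_{I\in\mathcal C,\ I\subset R}\ \langle x,e_I\rangle\sum_{L\in\ch(I)}\zeta_Lq_L.
\]
By \eqref{twosided}, Cauchy--Schwarz, Lemma \ref{rho} and the definition of $\mathcal C$,
\begin{align*}
\|\Xi_Rx\|^2&\lesssim\sum_J\rho_J^\theta m_J\Big(\sum_{L\supset J,\ \widehat L\in\mathcal C}\|\one_{\widehat L}x\|\frac{\ell_J}{\ell_L}|q_L|_L\Big)^2\\
&\lesssim\sum_{I\in\mathcal C}\|\one_Ix\|^2\sum_{L\in\ch(I)}|q_L|_L^2\sum_{J\subset L}\frac{\ell_J}{\ell_L}\rho_J^\theta m_J\lesssim\sum_{I\in\mathcal C}\rho_I^{\theta'}\|\one_Ix\|^2\le\lambda\|x\|^2.
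\end{align*}
Set $\iota^+=(\iota,\zeta)$ and $S_R^+=\lambda^{-1/2}(S_R,\Xi_R)$. For $R\in\mathcal C$, the operator $A_R^+=S^+_R-\sum_{L\in\ch(R)}S_L^+$ has norm $\lesssim1$. By (P3), it satisfies \eqref{rank} with $\iota^+$ in place of $\iota$. The operators $S_L^+$ with $L\in\mathcal L$ may still be large.

For $R\in\mathcal C\cup\mathcal L$, the last term of \eqref{HW} for $W'$ at $R$ is $\lesssim\|\zeta_Rp\|^2$ for every $p\in\mathcal P$. So \eqref{HW} for $W'$ gives
\[
\|\iota_Rp\|\lesssim\|\iota_Rp-\lambda^{-1/2}S_Rx\|+\|x\|+\|\zeta_Rp\|.
\]
Also $\|\zeta_Rp\|\le\|\zeta_Rp-\lambda^{-1/2}\Xi_Rx\|+C\|x\|$. Therefore
\begin{equation}\label{plus}
\|\iota_R^+p\|\lesssim\|\iota_R^+p-S_R^+x\|+\|x\|,\qquad p\in\mathcal P,\ x\in X_R.
\end{equation}

Let $S^{\mathcal L}=\sum_{L\in\mathcal L}S_L^+$. Suppose $x\in X_R$, and let $y$ be a target vector at $R$ with $\one_Ly\in\iota_L^+\mathcal P$ for all $L\in\mathcal L$. Then
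\begin{equation}\label{trunc}
\|S^{\mathcal L}x\|\lesssim\|y-S_R^+x\|+\|x\|.
\end{equation}
Indeed, by \eqref{rank} the vector $y_L=\one_L(y-S_R^+x)+S_L^+x$ lies in $\iota_L^+\mathcal P$. So \eqref{plus} at $L$ gives
\[
\|S^+_Lx\|\le\|y_L\|+\|y_L-S_L^+x\|\lesssim\|\one_L(y-S_R^+x)\|+\|\one_Lx\|.
\]
Squaring and summing over $L$ proves \eqref{trunc}.

\emph{Step 3: renorming the domain.} Let $\Theta=(1+(S^{\mathcal L})^*S^{\mathcal L})^{-1/2}$. This contraction commutes with $\one_R$ for all $R\in\mathcal C\cup\mathcal L$. Put $S_R^\flat=S_R^+\Theta$ and $\jmath^\flat=\Theta\jmath$. Now $\|S_L^\flat\|\le1$ for $L\in\mathcal L$. So $S^\flat$, with the maps $\jmath^\flat$ and $\iota^+$, is a tree operator on $\mathcal C\cup\mathcal L$. Its target side is accretive, by \eqref{plus} and $\|\Theta\|\le1$.

We claim that its domain side has the same type as that of $S$. Let $u\in X_R$ be testable for $S$. Choose a nonzero $f\in X_R$ with $|\langle u,f\rangle|\gtrsim\|u\|(\|f\|+\|S_Rf\|)$, and put $x=\Theta^{-1}f$. By \eqref{trunc} with $y=0$ and the bound for $\Xi_R$,
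\[
\|x\|+\|S_R^\flat x\|\lesssim\|f\|+\|S^{\mathcal L}f\|+\|S_R^+f\|\lesssim\|f\|+\|S_Rf\|.
\]
Since $\langle\Theta u,x\rangle=\langle u,f\rangle$ and $\|\Theta u\|\le\|u\|$, the vector $\Theta u$ is testable for $S^\flat$. So accretivity and (P1) are preserved.

Condition (P2) is preserved because $\Theta$ is a contraction. For (P3), note that $A_R^{+*}(y,z)$ differs from $\lambda^{-1/2}A_R^*y$ by a multiple of $e_R\in\mathbb C\jmath_R1$. Thus (P3) for the domain side holds with the same polynomials. Its vector $e'_R\in\mathbb C\iota_R1$ is replaced by $\lambda^{-1/2}(e_R',0)\in\mathbb C\iota_R^+1$. This proves the claim.

\emph{Step 4: conclusion.} The operator $S^\flat$ has one more accretive side than was assumed for $S$, and its constants do not depend on $\lambda$. By the outer inductive hypothesis, $\|S_Q^\flat\|\lesssim1$. This means that
\[
\|S_Q^+f\|\lesssim\|f\|+\|S^{\mathcal L}f\|,\qquad f\in X_Q.
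\]
The vector $h^+=(h,0)$ satisfies $\one_Lh^+\in\mathbb C\iota_L^+1$ for $L\in\mathcal L$. So \eqref{trunc} applies with $y=h^+$, and
\[
\|h\|\le\|h^+-S_Q^+f\|+\|S_Q^+f\|\lesssim\|h^+-S_Q^+f\|+\|f\|\lesssim\|h-\lambda^{-1/2}S_Qf\|+\|f\|.
\]
Taking $f=\lambda^{1/2}x$ gives \eqref{hgoal}. This completes the proof of Theorem \ref{treeTb}. \qed

\section{Finishing the proof}

We may assume $T\ne0$, so that $a(0,t)>0$ for all large $t$. Let $f\in L^2(\sigma)$ have compact support. Choose a scale $t\ge t_0$ with $a(0,t)>0$ such that $B(0,t)$ contains the supports of $f$ and $Tf$. Since $a$ is bounded, $2^{-\epsilon j}a(0,2^jt)$ attains its maximum at some $j\ge0$. The scale $\tau=2^jt$ is then regular at $0$. By Lemma \ref{capture}(1), there is a good cube $Q_0\supset B(0,2\tau)$ of side $2^{\mathbf r}\tau$. We build the tree with root $Q_0$.

Define the model \eqref{model} using Proposition \ref{smoothsym} and its dual in case (1), and Proposition \ref{energysym} and its dual in case (2). Let $X$ and $Y$ be the spaces $L^2(\sigma\times\mathbb P)$ and $L^2(\omega\times\mathbb P)$ on the root. Let $X_Q^\circ$ and $Y_Q^\circ$ consist of the functions supported on the part of $Q$ outside its children. Let $\iota$ and $\jmath$ be the restriction maps on polynomials. Then the model is a tree operator.

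In case (2), and in case (1) with $k=0$, we take $\mathcal P=\mathbb C$. Both sides are then accretive by Lemma \ref{transfer}.

In case (1) with $k\ge1$, both sides are polynomial. Condition (P1) is Lemma \ref{transfer}. Condition (P2) holds because $|p-p(z)|\le|p|_Q$ on $Q$ for every $z\in Q$, and $p-p(z)$ vanishes at $z$. Condition (P3) is Proposition \ref{smoothsym}, with $e_Q=|Q|_\sigma^{-1/2}\one_Q$.

In every case Theorem \ref{treeTb} gives $\|S_{Q_0}\|\lesssim1$. The function $f$ is deterministic and vanishes on $\partial_{\eta\ell_0}Q_0$ for $\eta=2^{-\mathbf r-1}$. So \eqref{compare} yields
\[
\|Tf\|_{L^2(\omega)}=\|T_{Q_0}f\|\le\|S_{Q_0}f\|+C\|f\|\lesssim\|f\|_{L^2(\sigma)}.
\]
This proves Theorem \ref{main}. Taking the supremum over truncations gives Theorem \ref{brief}. \qed

\end{document}
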